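# Global well-posedness of the cubic NLS in the energy space on arbitrary compact three-dimensional domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing cubic Schrödinger equation is globally well posed in the energy space on every bounded $C^{1,1}$ domain of $\mathbb R^3$, with Dirichlet or Neumann condition. The same holds on every compact three-manifold with a Lipschitz metric. Uniqueness is unconditional, the flow is real analytic, and Sobolev norms of order at most three grow at most exponentially.

## 1. Introduction

Let $M$ be a compact three-dimensional $C^{1,1}$ manifold, with possibly empty boundary, carrying a Lipschitz Riemannian metric. The main example is the closure of a bounded $C^{1,1}$ domain in $\mathbb R^3$. Let $A=-\Delta$ with the Dirichlet or the Neumann condition. For $s\ge0$ let $\mathcal H^s=D((1+A)^{s/2})$, with dual $\mathcal H^{-s}$. Thus $\mathcal H^1$ is $H^1_0(M)$ or $H^1(M)$. We study
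$$i\partial_tu-Au=\mu|u|^2u,\qquad u(0)=u_0,\qquad \mu=\pm1. \tag{1}$$

### Previous results

**General domains.** For smooth bounded domains with the Dirichlet condition and $\mu=1$, Planchon [Pl] proved global well-posedness in $\mathcal H^s$ for $1<s\le3$. Uniqueness holds in an auxiliary space, and the growth bound is triple exponential. He also proved local well-posedness in a logarithmically weighted Besov space strictly smaller than $H_0^1$. In the energy space, Blair, Smith and Sogge [BSS2] treat general smooth boundaries, but only nonlinearities of less than cubic growth.

**Special boundaries.** Anton [An2] treats radial data on the ball. Ivanovici [Iv] proved existence and uniqueness in $C(\mathbb R;H^1_0)$, and exponential growth bounds, when the metric near the boundary is the Friedlander model of a strictly convex domain.

**Closed smooth manifolds.** Burq, Gérard and Tzvetkov [BGT1] proved global well-posedness for $s>1$, and existence and uniqueness in $H^1$. Their Yudovich argument does not give a Lipschitz flow on $H^1$. They obtained such a flow on $S^3$ and $S^2\times S^1$ for subquintic nonlinearities [BGT2], following Bourgain's result on $\mathbb T^3$ [Bo]. In the introduction of [BGT2] they conjectured the same for every closed three-manifold. Exponential growth bounds on closed manifolds are due to [PTV], and were improved under nonpositive curvature in [HQ].

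### New results

**Theorem 1.** *Let $\mu=1$.*

*(a) For every $u_0\in\mathcal H^1$, (1) has a solution $u(t)=\Phi_t(u_0)$ in $C(\mathbb R;\mathcal H^1)$, which conserves mass and energy. On any interval $I\ni0$ it is the only solution in $L^\infty(I;\mathcal H^1)$.*

*(b) For $1\le s\le3$ and $T<\infty$, the map $u_0\mapsto u$ is real analytic from $\mathcal H^s$ to $C([-T,T];\mathcal H^s)$.*

*(c) For each $R$ there is $C$ such that, for data of $\mathcal H^1$ norm less than $R$,*
$$\|\Phi_t(u_0)-\Phi_t(u_0')\|_{\mathcal H^\sigma}\le Ce^{C|t|}\|u_0-u_0'\|_{\mathcal H^\sigma}\qquad(|\sigma|\le1),$$
$$\|\Phi_t(u_0)\|_{\mathcal H^s}\le Ce^{C|t|}\|u_0\|_{\mathcal H^s}\qquad(1\le s\le3).$$

*For $\mu=-1$, these statements hold for $\|u_0\|_{\mathcal H^1}<R$ and $|t|\le T(R)$. The solution is global if $\|u_0\|_{L^2}\|u_0\|_{\mathcal H^1}$ is small.*

To my knowledge, even uniqueness of finite-energy solutions is new for general smooth bounded domains. On closed smooth manifolds the new part is the Lipschitz and analytic dependence in $H^1$, which settles the cubic case of the conjecture in [BGT2].

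Theorem 1 rests on a product estimate. Write $\mathcal L=i\partial_t-A$. For a compact interval $I$, let $Z^s(I)$ be the space with norm
$$\|f\|_{Z^s}=\|f\|_{L^\infty(I;\mathcal H^s)}+\|\mathcal Lf\|_{L^\infty(I;\mathcal H^{s-1})}.$$
Since $\mathcal H^1\subset L^6$, every solution of (1) in $L^\infty\mathcal H^1$ lies in $Z^1$.

**Theorem 2.** *For $|I|\le1$,*
$$\|vw\|_{L^2(I\times M)}\lesssim|I|^{1/4}\|v\|_{Z^1}\|w\|_{Z^0},\qquad \|v\nabla v'\|_{L^2(I\times M)}\lesssim|I|^{1/4}\|v\|_{Z^1}\|v'\|_{Z^1}.$$

### Method

For $L^2$-normalized waves of frequencies $K\le N$, the bilinear estimate of [Pl] is $\|v_Kw_N\|_{L^2([0,1]\times M)}\lesssim K$. This just fails to sum in $H^1$. We gain a factor $(K/N+1/K)^\delta$, of the form used on the torus in [HTT].

To do so, we split the slow wave into packets in two of the three variables. The fast wave carries little mass in any thin slab transverse to its motion. A counting argument shows that the packets cannot repeatedly focus where that mass lies.

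Several ingredients come from earlier work:

- Reflection across the boundary is as in [An1, BSS1].
- Treating the nonlinearity as a forcing term on time intervals of length $1/N$ goes back to [BGT1].
- Lemmas 3 and 4 adapt the interaction identities of [CKSTT, PV, Ta]. See [IT] for related variable-coefficient arguments.
- The use of $\partial_tu$ to obtain higher regularity follows [Ka, PTV].

## 2. Three tools

In Sections 2, 3 and 4.1, $g=(g^{jk}(x))$ is a real symmetric matrix on $\mathbb R^3$ with
$$\|g-\mathrm{Id}\|_\infty\le\varepsilon,\qquad \nabla g\in L^\infty. \tag{2}$$
We put $G=\partial_jg^{jk}\partial_k$ and $L=i\partial_t+G$. Each statement holds for all $\varepsilon$ below an absolute threshold. Implicit constants may depend on $\varepsilon$ and $\|\nabla g\|_\infty$, while $C_0$ denotes absolute constants.

We write $x'=(x_2,x_3)$. The norms of $L^2(\mathbb R^3)$ and $L^2(I\times\mathbb R^3)$ are $\|\cdot\|$ and $\|\cdot\|_I$. The Littlewood–Paley multipliers $P_{\le N}$ and $P_N$ have smooth real radial symbols, supported in $|\xi|\le2N$ and $N/2\le|\xi|\le2N$. Frequencies $K,N\ge1$ are dyadic.

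Call $f$ *regular* if it is Lipschitz from $I$ to $L^2$ and its spatial Fourier transform is supported in a fixed compact set, its *spectrum*. For such $f$,
$$\partial_t|f|^2+\operatorname{div}j_f=2\operatorname{Im}(\bar fLf),\qquad j_f=2\operatorname{Im}(\bar f\,g\nabla f). \tag{3}$$
Define
$$[f]_I^2=\sup_I\|f\|^2+\int_I\|f\|\,\|Lf\|\,dt.$$
By (3), for every $t_0\in I$,
$$[f]_I^2\le\|f(t_0)\|^2+3\int_I\|f\|\,\|Lf\|\,dt. \tag{4}$$
Averaging in $t_0$ gives
$$[f]_I^2\lesssim\lambda\int_I\big(\|f\|+\lambda^{-1}\|Lf\|\big)^2dt\qquad\text{if }|I|\ge\frac1{2\lambda}. \tag{5}$$
We also use the product rule
$$L(\chi f)=\chi Lf+i(\partial_t\chi)f+2\nabla\chi\cdot g\nabla f+(G\chi)f. \tag{6}$$

**Lemma 3 (transversality).** *Let $|\zeta|\le3$ and $\zeta_1\ge1/4$. Let $w,v$ be regular, with spectra in $B(N\zeta,\varepsilon N)$ and $B(0,\varepsilon N)$ respectively. Then*
$$\sup_s\int_I\int_{x_1=s}\big(|w|^2+N^{-2}|\nabla w|^2\big)\,dx'dt\lesssim N^{-1}[w]_I^2. \tag{7}$$
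*If the spectrum of $v$ projects into a disc of radius $r$ in the $\xi'$ plane, then*
$$\|vw\|_I^2\lesssim r^2N^{-1}[v]_I^2[w]_I^2. \tag{8}$$

*Proof.* Put $R_f=\int|f|^2dx'$, $J_f=\int j_f^1\,dx'$, and
$$B(f,h)=\sup_s\Big(\int_I\int R_f(t,x_1+s)R_h(t,x_1)\,dx_1dt\Big)^{1/2}.$$
This is finite for regular functions. It is a seminorm in each argument, and it is unchanged when one argument is translated in space. So convolving one argument with a kernel multiplies $B$ by at most the $L^1$ norm of that kernel. With $B=B(w,v)$, the spectral assumptions therefore give
$$B((\nabla-iN\zeta)w,v)+\varepsilon B(\nabla w,v)+B(w,\nabla v)\le C_0\varepsilon NB.$$
By (3),
$$\frac d{dt}\iint_{x_1>y_1+s}R_w(x_1)R_v(y_1)=\int\big(J_w(x_1+s)R_v(x_1)-R_w(x_1+s)J_v(x_1)\big)dx_1+e(t),$$
where $\int_I|e|\le C_0[v]_I^2[w]_I^2$. Moreover,
$$\big|j^1_w-2N\zeta_1|w|^2\big|\le2|w|\big(|(\nabla-iN\zeta)w|+\varepsilon|\nabla w|\big),\qquad|j_v|\le4|v||\nabla v|.$$
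Integrate over $I$, apply Cauchy–Schwarz, and take the supremum in $s$. This yields
$$2N\zeta_1B^2\le C_0\varepsilon NB^2+C_0[v]_I^2[w]_I^2.$$
Hence $B^2\lesssim N^{-1}[v]_I^2[w]_I^2$. Bernstein's inequality in $x'$ gives $\sup_{x'}|v|^2\lesssim r^2R_v$, and (8) follows.

For (7), repeat the argument with $\int_{x_1>s}R_w$ in place of the double integral and $\sup_s(\int_IR_f(t,s)dt)^{1/2}$ in place of $B(f,v)$. ∎

**Lemma 4 (interaction Morawetz estimate).** *Let $f$ be regular with spectrum in $B(0,2N)$, and let $|I|\ge1/N$. With $b=\|f\|+N^{-1}\|Lf\|$,*
$$\int_I\int|f|^4\,dxdt\lesssim N^2\int_Ib^4\,dt.$$

*Proof.* Let $h=P_{\le N}g$. Then $|h-\mathrm{Id}|\le C_0\varepsilon$, $|\nabla h|\lesssim1$ and $|h-g|\lesssim N^{-1}$. The function $F=i\partial_tf+h^{pq}\partial_{pq}f$ has spectrum in $B(0,4N)$, so $\|F\|+N^{-1}\|\nabla F\|\lesssim Nb$. Set
$$\rho=|f|^2,\quad V=h\nabla f,\quad j=2\operatorname{Im}(\bar fV),\quad S^{kl}=4\operatorname{Re}(\bar V^kV^l)-h^{kp}h^{lq}\partial_{pq}\rho.$$
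Direct differentiation gives
$$\partial_t\rho+\partial_kj^k=e^0,\qquad\partial_tj^k+\partial_lS^{kl}=e^k.$$
Each error term contains $F$, $\nabla F$, or exactly one derivative of $h$:
$$|e^0|\lesssim|f|(|F|+|\nabla f|),\qquad|e^k|\lesssim|f|(|\nabla F|+|\nabla^2f|)+|\nabla f|(|F|+|\nabla f|).$$
Thus $\|e^0\|_{L^1}\lesssim Nb^2$ and $\|e^k\|_{L^1}\lesssim N^2b^2$.

Let $\phi(x)=|x|$ and $\mathcal M(t)=\iint\partial_k\phi(x-y)j^k(x)\rho(y)$. Then $|\mathcal M|\lesssim N\|f\|^4$, and
$$\mathcal M'=\iint\partial_{kl}\phi(x-y)\big(S^{kl}(x)\rho(y)-j^k(x)j^l(y)\big)+O(N^2b^4).$$
The form $Q=\nabla^2\phi(x-y)$ is nonnegative and is unchanged when $x,y$ are swapped. Also
$$Q(j(x),j(y))\le2Q(V,\bar V)(x)\rho(y)+2Q(V,\bar V)(y)\rho(x).$$
So the terms containing $V$ and $j$ have a nonnegative sum. Put $\Theta_{kl}=\partial_{kl}\phi*\rho$. Hardy's inequality gives $|\Theta|\lesssim Nb^2$ and $|\nabla\Theta|\lesssim N^2b^2$. Integrating the remaining term by parts twice, we obtain
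$$\mathcal M'\ge-\int h^{kp}h^{lq}(\partial_{pq}\Theta_{kl})\,\rho-CN^2b^4.$$
The Fourier transform of $-\partial_{pq}\Theta_{kl}$ is $8\pi\xi_p\xi_q\xi_k\xi_l|\xi|^{-4}\hat\rho$. By Plancherel,
$$\mathcal M'\ge(8\pi-C_0\varepsilon)\|\rho\|^2-CN^2b^4.$$
Now integrate over $I$ and use
$$\sup_I\|f\|^4\le|I|^{-1}\int_I\|f\|^4+4\int_I\|f\|^3\|Lf\|\lesssim N\int_Ib^4.\qquad∎$$

**Lemma 5 (commutators).** *(a) Let $\psi\in C_c^\infty(\mathbb R^2)$, $r>0$, and $\Psi_k=\psi(D'/r-k)$ for $k\in\mathbb Z^2$. Then*
$$\sum_k\|[\Psi_k,\gamma]f\|^2\lesssim\min\big(\|\gamma\|_\infty,\,r^{-1}\|\nabla\gamma\|_\infty\big)^2\|f\|^2.$$
*(b) For $q\in C_c^\infty(\mathbb R^3\setminus0)$,*
$$\sum_N\|[G,q(D/N)]f\|^2\lesssim\|f\|_{H^1}^2,\qquad\sum_NN^{-2}\|[G,q(D/N)]f\|^2\lesssim\|f\|^2.$$
*Also $\|[G,P_{\le N}]f\|\lesssim N\|f\|$.*

*Proof.* (a) Identify $z\in\mathbb R^2$ with $(0,z)$. Then $[\Psi_k,\gamma]f(x)=\int e^{ik\cdot z}h_x(z)\,dz$, where
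$$h_x(z)=\check\psi(z)\big(\gamma(x-z/r)-\gamma(x)\big)f(x-z/r).$$
Periodization, Parseval and Cauchy–Schwarz bound the sum of squares over $k$ by $C\int\langle z\rangle^3|h_x(z)|^2dz$. Integrate in $x$.

(b) We use the theorem of Coifman and Meyer [CM]: if $p\in S^1_{1,0}$ and $\gamma$ is Lipschitz, then $[p(D),\gamma]$ is bounded on $L^2$. The bound depends only on $\|\nabla\gamma\|_\infty$ and finitely many seminorms of $p$.

For a multiplier $p=p(D)$ we have the operator identities
$$[G,p]=\big((\partial_jg^{jk})p+[g^{jk},p\partial_j]\big)\partial_k=(\partial_jg^{jk})p\partial_k+p\partial_j\circ(\partial_kg^{jk})+[g^{jk},p\partial_j\partial_k].$$
So $[G,p]$ maps $H^1$ to $L^2$ if $p\in S^0$, and $L^2$ to $L^2$ if $p\in S^{-1}$. Apply this to $\sum\pm q(D/N)$ and $\sum\pm N^{-1}q(D/N)$, and average over the signs. For the last assertion take $p=N^{-1}P_{\le N}$. ∎

## 3. The gain for separated frequencies

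**Lemma 6 (counting).** *Let $m\ge1$ be an integer and $1\le\theta\le2$. Let $\Lambda=\{k\in\mathbb Z^2:|k|\le10m\}$, and let $d(n,k)=\lfloor\theta nk/m\rfloor$, taken componentwise. For $0\le n<m$ and $y=(y_2,y_3)\in\mathbb Z^2$, let $\nu_{n,y}\ge0$ satisfy*
$$\sum_{y_3}\nu_{n,y}\le W\qquad\text{for all }n,y_2.$$
*Then, for every $c\in\ell^2(\mathbb Z^2\times\Lambda)$,*
$$\sum_{n,y}\nu_{n,y}\Big|\sum_{k\in\Lambda}c_{y-d(n,k),k}\Big|^2\lesssim Wm^2\log(2m)\sum_{p,k}|c_{p,k}|^2.$$

*Proof.* Let $U:\ell^2\to\ell^2(\nu)$ be the operator in question. The kernel of $UU^*$ with respect to $\nu$ is the symmetric function
$$\#\{k\in\Lambda:\ y-y'=d(n,k)-d(n',k)\}.$$
Put $\ell=1+|n-n'|$. The kernel vanishes unless $|y-y'|\lesssim\ell$. It is $O(m^2/\ell^2)$, because for $n\ne n'$ the equation confines $k$ to a square of side $2m/|n-n'|$.

For fixed $n'$, a square of side $O(\ell)$ has $\nu$-measure $O(\ell W)$. Schur's test gives
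$$\|UU^*\|\lesssim\sum_{\ell=1}^m\frac{m^2}{\ell^2}\,\ell W\lesssim Wm^2\log(2m).\qquad∎$$

**Proposition 7.** *Let $m\ge1$ be an integer, $K\ge m^3$ and $|I|\ge1/K$. Let $|\zeta|\le3$ and $\zeta_1,\zeta_2\ge1/4$. For $N\ge\max(m^2,\varepsilon^{-1})K$, let $w_N$ be regular with spectrum in $B(N\zeta,\varepsilon N)$, and assume*
$$\sum_N\big(\|w_N\|+N^{-1}\|Lw_N\|\big)^2\le1\quad\text{for a.e. }t. \tag{9}$$
*Let $v$ be regular with spectrum in $B(0,4K)$, and put*
$$a(t)=\|v\|+\frac1{mK}\|Lv\|+\frac mK\|(g-\mathrm{Id})\nabla v\|.$$
*Then*
$$\sum_N\|vw_N\|_I^2\lesssim K^2\,\frac{\log(2m)}m\int_Ia^2\,dt.$$

*Proof.* By subdividing and translating, we may assume $I=[0,\tau]$, where $\tau=\theta/(2mK)$ and $1\le\theta\le2$. Split $I$ into the intervals $I_n=[n\tau/m,(n+1)\tau/m]$, $0\le n<m$. Fix $\chi\in\mathcal S(\mathbb R^2)$ with $\hat\chi$ supported in the unit disc and $|\chi|\ge1$ on the disc of radius $30$.

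*Step 1: the fast waves.* Put $\chi_y=\chi(m^2x'-y)$ and $w_{N,y}=\chi_yw_N$ for $y\in\mathbb Z^2$. Fix $y_2$, and set
$$\omega(x)=\langle m^2x_2-y_2\rangle^{-2},\qquad E(t)=\int\omega\big(|w_N|^2+N^{-2}|\nabla w_N|^2\big)dx.$$
We have $\sum_{y_3}(|\chi_y|^2+m^{-4}|\nabla\chi_y|^2+m^{-8}|G\chi_y|^2)\lesssim\omega$. Since $m^2\le N$, (6) gives
$$\sum_{y_3}\|w_{N,y}\|^2\lesssim\min(\|w_N\|^2,E),\qquad\sum_{y_3}\|Lw_{N,y}\|^2\lesssim\|Lw_N\|^2+m^4N^2E.$$
Consequently
$$\sum_{y_3}\|w_{N,y}\|\,\|Lw_{N,y}\|\lesssim\|w_N\|\,\|Lw_N\|+m^2NE.$$
Because $\zeta_2\ge1/4$, we may apply (7) in the direction $x_2$. It gives $\int_{I_n}E\lesssim m^{-2}N^{-1}[w_N]^2_{I_n}$. By (4),
$$\sum_{y_3}[w_{N,y}]_{I_n}^2\lesssim[w_N]^2_{I_n}.$$
Define $\nu_{n,y}=\sum_NN^{-1}[w_{N,y}]^2_{I_n}$. As $|I_n|\ge1/(2N)$, (5) and (9) imply
$$\sum_{y_3}\nu_{n,y}\lesssim|I_n|\le\frac1{m^2K}. \tag{10}$$

*Step 2: packets for the slow wave.* Choose $\psi\in C_c^\infty((-1,1)^2)$ with $\sum_k\psi(\cdot-k)=1$. Put
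$$\Psi_k=\psi(mD'/K-k),\qquad v_k=\Psi_kv,\qquad\eta_k=Kk/m.$$
Then $v=\sum_{k\in\Lambda}v_k$, and
$$Lv_k=\Psi_kLv+[(\partial_jg^{jl}),\Psi_k]\partial_lv+[g^{jl},\Psi_k]\partial_{jl}v,$$
$$(g-\mathrm{Id})\nabla v_k=\Psi_k(g-\mathrm{Id})\nabla v+[g,\Psi_k]\nabla v.$$
Use Plancherel, Lemma 5(a) with $r=K/m$, and $m^2\le K$. We obtain
$$\sum_k\Big(\|v_k\|^2+\frac{\|Lv_k\|^2}{m^2K^2}+\frac{m^2}{K^2}\|(g-\mathrm{Id})\nabla v_k\|^2+\frac{m^2}{K^2}\|(\nabla'-i\eta_k)v_k\|^2\Big)\lesssim a^2. \tag{11}$$

For $p\in\mathbb Z^2$ define
$$\chi_{p,k}=\chi\big(m^2(x'-2t\eta_k)-p\big),\qquad v_{p,k}=\chi_{p,k}v_k.$$
By (6),
$$Lv_{p,k}=\chi_{p,k}Lv_k+2\nabla'\chi_{p,k}\cdot(\nabla'-i\eta_k)v_k+2\nabla\chi_{p,k}\cdot(g-\mathrm{Id})\nabla v_k+(G\chi_{p,k})v_k.$$
Here $\sum_p(|\chi_{p,k}|^2+m^{-4}|\nabla\chi_{p,k}|^2+m^{-8}|G\chi_{p,k}|^2)\lesssim1$. Together with (11) and $m^4\le mK$, this gives
$$\sum_{p,k}\big(\|v_{p,k}\|^2+(mK)^{-2}\|Lv_{p,k}\|^2\big)\lesssim a^2.$$
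Set $c_{p,k}=[v_{p,k}]_I$. By (5) with $\lambda=mK$,
$$\sum_{p,k}c_{p,k}^2\lesssim mK\int_Ia^2\,dt. \tag{12}$$

*Step 3: summation.* The sets
$$Q_{n,y}=\{(t,x):t\in I_n,\ m^2x'-y\in[0,1)^2\}$$
cover $I\times\mathbb R^3$. On $Q_{n,y}$ write $t=(n+\sigma)\tau/m$ with $0\le\sigma\le1$. Then $2m^2t\eta_k=\theta(n+\sigma)k/m$. So for $p=y-d(n,k)$, the argument of $\chi_{p,k}$ has length at most $20+2\sqrt2$. Therefore, on $Q_{n,y}$,
$$|vw_N|\le\sum_{k\in\Lambda}|v_{y-d(n,k),k}\;w_{N,y}|.$$

Multiplication by the cutoffs enlarges spectra by at most $m^2\le K/m$. Hence (8) applies on $I_n$ to each product on the right, with $r=3K/m$ and with $5\varepsilon$ in place of $\varepsilon$. This gives
$$\sum_N\|vw_N\|_I^2\lesssim\frac{K^2}{m^2}\sum_{n,y}\nu_{n,y}\Big(\sum_kc_{y-d(n,k),k}\Big)^2.$$
By Lemma 6, (10) and (12), the right side is at most a constant times
$$\frac{K^2}{m^2}\cdot\frac1{m^2K}\cdot m^2\log(2m)\cdot mK\int_Ia^2=K^2\,\frac{\log(2m)}m\int_Ia^2.\qquad∎$$

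We next remove the term $(g-\mathrm{Id})\nabla v$ by freezing the coefficients on small cubes.

**Proposition 8.** *Let $m,K,I$ be as in Proposition 7. Let $v$ be regular with spectrum in $B(0,2K)$, and let $\|w\|_{L^\infty L^2}+\|Lw\|_{L^\infty H^{-1}}\le1$. Then*
$$\sum_{N\ge\max(m^2,\varepsilon^{-1})K}\|v\,P_Nw\|_I^2\lesssim\frac{\log(2m)}m\int_I\big(K\|v\|+\|Lv\|\big)^2dt.$$

*Proof.* Write $P_N$ as a fixed finite sum of multipliers $q(D/N)$, with each $q$ supported in a ball $B(\zeta,\varepsilon)$, $1/2\le|\zeta|\le2$. Fix one $q$ and put $w_N=q(D/N)w$. These functions are regular, and Lemma 5(b) gives (9) up to a constant. After a rotation, $\zeta$ is a positive multiple of $(1,1,0)$, so $\zeta_1=\zeta_2>1/3$.

Choose $\vartheta\in\mathcal S(\mathbb R^3)$ with $\hat\vartheta$ supported in the unit ball and $|\vartheta|\ge1$ on $[0,1]^3$. For $z\in\mathbb Z^3$ put $v^z=\vartheta(mx-z)v$ and $g_z=g(z/m)$. Then $|v|^2\le\sum_z|v^z|^2$, and $v^z$ has spectrum in $B(0,3K)$. From (6) and $|g(x)-g_z|\lesssim|mx-z|/m$ we get
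$$\sum_z\Big(\|v^z\|+\frac{\|Lv^z\|}{mK}+\frac mK\|(g-g_z)\nabla v^z\|\Big)^2\lesssim\big(\|v\|+K^{-1}\|Lv\|\big)^2. \tag{13}$$

For each $z$, substitute $x=g_z^{1/2}\tilde x$. The coefficient matrix becomes
$$\mathrm{Id}+g_z^{-1/2}(g-g_z)g_z^{-1/2},$$
and frequencies are multiplied by $g_z^{1/2}$. In these coordinates Proposition 7 applies to $v^z$ and $(w_N)$, with $3\varepsilon$ and $g_z^{1/2}\zeta$ in place of $\varepsilon$ and $\zeta$. The constants are uniform in $z$. Sum over $z$ using (13). ∎

## 4. Proof of Theorem 2

### 4.1. Summing over frequencies

**Proposition 9.** *Let $|I|\le1$ and let $K_0\ge1/|I|$ be dyadic. Suppose*
$$\|v\|_{L^\infty H^1}+\|Lv\|_{L^\infty L^2}\le1,\qquad\|w\|_{L^\infty L^2}+\|Lw\|_{L^\infty H^{-1}}\le1. \tag{14}$$
*Then $\|(v-P_{\le K_0}v)\,w\|_I\lesssim|I|^{1/2}$.*

*Proof.* Put $v_K=P_Kv$ for $K>K_0$. Put $w_N=P_Nw$ for $N>K_0$, $w_{K_0}=P_{\le K_0}w$, and $w_N=0$ for $N<K_0$. Let
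$$\alpha_K=K\|v_K\|+\|Lv_K\|,\qquad b_N=\|w_N\|+N^{-1}\|Lw_N\|.$$
By Lemma 5(b), $\sum\alpha_K^2+\sum b_N^2\lesssim1$ for a.e. $t$.

For every $j\in\mathbb Z$, Hölder's inequality and Lemma 4 give
$$\sum_K\|v_Kw_{2^jK}\|_I^2\lesssim2^j\sum_K\Big(\int_I\alpha_K^4\Big)^{1/2}\Big(\int_Ib_{2^jK}^4\Big)^{1/2}\lesssim2^j|I|. \tag{15}$$
Fix $j_0\ge4$ with $2^{j_0}\ge1/\varepsilon$. For $j\ge j_0$, Proposition 8 with $m=\lfloor\min(2^j,K)^{1/3}\rfloor$ gives
$$\sum_{N\ge2^jK}\|v_Kw_N\|_I^2\lesssim\min(2^j,K)^{-1/6}\int_I\alpha_K^2. \tag{16}$$
In particular, (15) and (16) imply
$$\sum_{K,N}\|v_Kw_N\|_I^2\lesssim|I|. \tag{17}$$

It suffices to bound finite partial sums of $\sum v_Kw_N$ uniformly. Write $N=2^jK$ and divide the terms into four classes.

1. **$j\le-j_0$.** For fixed $j$ the products have spectra in $|\xi|\sim K$, so they are almost orthogonal. By (15), the class contributes $\lesssim\sum_{j<0}2^{j/2}|I|^{1/2}$.
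2. **$j\ge j_0$ and $2^j\le K$.** For fixed $j$ the products have spectra in $|\xi|\sim2^jK$. By (16), the class contributes $\lesssim\sum_{j>0}2^{-j/12}|I|^{1/2}$.
3. **$j\ge j_0$ and $2^j>K$.** For fixed $K$ the products are almost orthogonal in $N$. By (16), the class contributes $\lesssim\sum_KK^{-1/12}|I|^{1/2}$.
4. **$|j|<j_0$.** Pointwise, $|\sum_Kv_Kw_{2^jK}|^2\le\sum_K|v_K|^2\sum_N|w_N|^2$. Apply (17). ∎

### 4.2. Reflection across the boundary

Near a boundary point, take a $C^{1,1}$ chart in which $M=\{x_3\ge0\}$, and let $g^{jk}$ be the dual metric. We first arrange that
$$g^{13}=g^{23}=0\quad\text{on }x_3=0. \tag{18}$$
For $j=1,2$, let $\beta_j$ be a bounded Lipschitz function on $\mathbb R^2$ equal to $-g^{j3}/g^{33}|_{x_3=0}$ near $0$. Let $B_j(\cdot,x_3)$ be its mollification at scale $x_3$. Then $|\nabla B_j|\lesssim1$ and $|\nabla^2B_j|\lesssim1/x_3$. So
$$y_j=x_j+x_3B_j(x),\qquad y_3=x_3$$
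is a $C^{1,1}$ map. On the boundary $dy_j=dx_j+\beta_jdx_3$, which is orthogonal to $dy_3$. Hence $y$ is a local chart satisfying (18). A block-diagonal linear change also makes $g(0)=\mathrm{Id}$. We call the resulting coordinates $x$ again.

Let $\mathsf R(x)=(x_1,x_2,-x_3)$, and extend $g$ to a small ball $B$ by $g(\mathsf Rx)=\mathsf Rg(x)\mathsf R$. By (18) the extension is Lipschitz. Let $\kappa=(\det g^{jk})^{-1/2}$ and $\Delta_g=\kappa^{-1}\partial_j\kappa g^{jk}\partial_k$. After shrinking $B$, we extend $g$ to $\mathbb R^3$ so that (2) holds.

For $f$ on $M$, let $\tilde f$ be its odd (Dirichlet) or even (Neumann) extension to $B$. For $\varphi$ compactly supported in $B$, let $\varphi^\flat=(\varphi\mp\varphi\circ\mathsf R)|_{x_3>0}$, with the minus sign in the Dirichlet case. If $f\in\mathcal H^1$ and $\varphi\in H^1$, then $\tilde f\in H^1(B)$, $\varphi^\flat\in\mathcal H^1$, and
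$$\int_B\tilde f\varphi\,\kappa=\int_Mf\varphi^\flat,\qquad\int_Bg\nabla\tilde f\cdot\nabla\varphi\;\kappa=\int_M\nabla f\cdot\nabla\varphi^\flat. \tag{19}$$
This has two consequences.

- If $\varphi\in H^2$, then $\varphi^\flat\in\mathcal H^2$ and $A\varphi^\flat=-(\Delta_g\varphi)^\flat$.
- If $f\in\mathcal H^2$, then $-\Delta_g\tilde f=\widetilde{Af}$ weakly. Interior $H^2$ regularity for Lipschitz coefficients gives $\tilde f\in H^2_{\rm loc}(B)$.

At interior points we use the same notation without reflection. In particular,
$$\mathcal H^2\subset W^{1,6}(M)\subset L^\infty(M). \tag{20}$$

Now fix $\chi\in C_c^\infty(B)$ equal to $1$ near $0$.

If $v\in Z^1$, then (19) shows that $(i\partial_t+\Delta_g)\tilde v=\widetilde{\mathcal Lv}$. Hence $V=\chi\tilde v$ satisfies
$$\|V\|_{L^\infty H^1}+\|LV\|_{L^\infty L^2}\lesssim\|v\|_{Z^1}.$$

If $w\in Z^0$, put $W=\chi\kappa\tilde w$. Testing against $(\chi\varphi)^\flat$, for $\varphi\in H^2(\mathbb R^3)$, gives
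$$\langle LW,\varphi\rangle=\langle\mathcal Lw,(\chi\varphi)^\flat\rangle-\int\tilde w\,\big(\Delta_g(\chi\varphi)-\chi G\varphi\big)\kappa.$$
The expression in parentheses is of first order in $\varphi$ and has bounded coefficients. Thus
$$\|W\|_{L^\infty L^2}+\|LW\|_{L^\infty H^{-1}}\lesssim\|w\|_{Z^0}.$$

If $v'\in Z^1$ and $V'=\chi\tilde v'$, then $W=\partial_lV'$ obeys the same bound with $\|v'\|_{Z^1}$ on the right, because
$$L\partial_lV'=\partial_lLV'-\partial_j\big((\partial_lg^{jk})\partial_kV'\big).$$

### 4.3. Conclusion

An element of $Z^s(I)$ is weakly continuous in $\mathcal H^s$. It can therefore be continued by the free flow to an interval $I'\supset I$ of length $|I|^{1/2}$ without increasing its norm. Do this for $v,w,v'$, and localize as above. After normalization, $V$ and $W$ satisfy (14) on $I'$.

Choose a dyadic $K_0$ with $1\le K_0|I'|<2$. Proposition 9 on $I'$ and the bound $\|P_{\le K_0}V\|_{L^\infty}\lesssim K_0^{1/2}$ give
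$$\|VW\|_I\lesssim|I'|^{1/2}+|I|^{1/2}K_0^{1/2}\lesssim|I|^{1/4}.$$
Finitely many of the sets $\{\chi=1\}$ cover $M$, so Theorem 2 follows. ∎

## 5. Proof of Theorem 1

### 5.1. The trilinear estimate

Let $0\in I$, $|I|\le1$, and $\mathcal DF(t)=-i\int_0^te^{-i(t-s)A}F(s)\,ds$. Let $F=v_1\bar v_2v_3$ with $v_j\in Z^1(I)$. Sobolev embedding gives
$$\|F\|_{L^\infty L^2}\lesssim\prod_j\|v_j\|_{L^\infty\mathcal H^1}. \tag{21}$$

Take $\phi_0\in\mathcal H^2$ and $\phi=e^{-itA}\phi_0$, so that $\|\phi\|_{Z^1}=\|\phi_0\|_{\mathcal H^1}$. For any interval $J\subset I$,
$$\Big(\int_Je^{isA}F\,ds,\ \phi_0\Big)_{\mathcal H^1}=\int_J\int_M\big(F\bar\phi+\nabla F\cdot\nabla\bar\phi\big).$$
To justify the integration by parts at a fixed time, approximate the $v_j$ by Lipschitz elements of $\mathcal H^1$. Then $F$ converges in $L^2$ and $\nabla F$ in $L^{6/5}$, while $\nabla\phi\in L^6$ by (20).

Up to permutation of the $v_j$, each term of the integrand is bounded by $|v_1v_2||v_3\phi|$ or $|v_1\nabla v_2||v_3\nabla\phi|$. Theorem 2 and duality give
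$$\Big\|\int_Je^{isA}F\,ds\Big\|_{\mathcal H^1}\lesssim|J|^{1/2}\prod_j\|v_j\|_{Z^1}. \tag{22}$$
In particular $\mathcal DF\in C(I;\mathcal H^1)$.

Give $X=C(I;\mathcal H^1)\cap Z^1(I)$ the norm
$$\|u\|_X=\|u\|_{L^\infty\mathcal H^1}+|I|^{1/8}\|\mathcal Lu\|_{L^\infty L^2}.$$
We have $\mathcal L\mathcal DF=F$ and $\|u\|_X\le\|u\|_{Z^1}\le|I|^{-1/8}\|u\|_X$. So (21) and (22) yield
$$\|\mathcal D(v_1\bar v_2v_3)\|_X\lesssim|I|^{1/8}\prod_j\|v_j\|_X. \tag{23}$$

### 5.2. Local existence and uniqueness

Let $\|u_0\|_{\mathcal H^1}<R$ and $I=[-T,T]$, where $T=c(1+R)^{-16}$ with $c$ small. By (23), the map
$$u\mapsto e^{-itA}u_0+\mu\mathcal D(|u|^2u)$$
is a contraction on the ball of radius $2R$ in $X$. It is a real polynomial in $(u_0,u)$. By the analytic implicit function theorem, its fixed point depends real analytically on $u_0$.

Any solution in $L^\infty\mathcal H^1$ lies in $Z^1$ and satisfies Duhamel's formula. By (22) it lies in $X$. Given two such solutions with the same data, apply (23) to their difference on successive short intervals, whose length depends only on the $L^\infty\mathcal H^1$ norms. It follows that they coincide.

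### 5.3. The linearized flow

Let $S(t)=d\Phi_t(u_0)$, a real-linear operator on $\mathcal H^1$. The function $z=S(t)z_0$ solves
$$i\partial_tz=Az+\mu(2|u|^2z+u^2\bar z).$$
For $c$ small, (23) gives $\|S(t)-e^{-itA}\|_{\mathcal H^1\to\mathcal H^1}\le1/2$. So $S(t)$ and its inverse have norm at most $2$.

The right side of the linearized equation is symmetric for $\operatorname{Re}(\cdot,\cdot)_{L^2}$. Its solutions lie in $C\mathcal H^1\cap C^1\mathcal H^{-1}$, so $\operatorname{Im}(z,z')_{L^2}$ is conserved for any two of them. Thus
$$\operatorname{Im}(S(t)z_0,z_1)_{L^2}=\operatorname{Im}(z_0,S(t)^{-1}z_1)_{L^2}.$$
This pairing identifies $\mathcal H^{-1}$ with the real dual of $\mathcal H^1$. Hence $S(t)$ extends to $\mathcal H^{-1}$ as the transpose of $S(t)^{-1}$. By interpolation,
$$\|S(t)\|_{\mathcal H^\sigma\to\mathcal H^\sigma}\lesssim1\qquad(|\sigma|\le1,\ t\in I). \tag{24}$$
By density, $S(t)$ is strongly continuous in $t$ on each of these spaces.

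Let $\mathcal B_\sigma$ be the Banach algebra of bounded families, indexed by $t\in I$, of real-linear operators on $\mathcal H^\sigma$. The map $u_0\mapsto S(\cdot)$ is analytic into $\mathcal B_1$. Inversion and transposition are analytic, so it is also analytic into $\mathcal B_{-1}$. It is therefore analytic into $\mathcal B_1\cap\mathcal B_{-1}$, which embeds continuously in $\mathcal B_\sigma$ for $|\sigma|\le1$.

### 5.4. Higher regularity

For $|t|<T$ and small $h$, uniqueness gives $u(t+h)=\Phi_t(u(h))$. Hence
$$\frac{u(t+h)-u(t)}h=\int_0^1d\Phi_t\big(u_0+\theta(u(h)-u_0)\big)\,d\theta\;\frac{u(h)-u_0}h.$$
As $h\to0$, $u(h)\to u_0$ in $\mathcal H^1$. So the averaged operator tends to $S(t)$ in the operator norm of $\mathcal H^{-1}$. Since $u\in C^1(I;\mathcal H^{-1})$, we get $\partial_tu(t)=S(t)\partial_tu(0)$. Equivalently,
$$(1+A)u(t)=iS(t)\big[-i(Au_0+\mu|u_0|^2u_0)\big]+u(t)-\mu|u(t)|^2u(t). \tag{25}$$

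The cubic map is a bounded polynomial from $\mathcal H^1$ to $L^2$. By (20), it is also a bounded polynomial from $\mathcal H^2$ to $\mathcal H^1$, and
$$\||u|^2u\|_{\mathcal H^1}\lesssim\|u\|_{\mathcal H^1}^2\|u\|_{\mathcal H^2}. \tag{26}$$
Read (25) in $\mathcal H^{s-2}$, first for $1\le s\le2$. Then do the same for $2<s\le3$, using the case $s=2$ for the cubic term. By Section 5.3, $u_0\mapsto u$ is analytic from $\{u_0\in\mathcal H^s:\|u_0\|_{\mathcal H^1}<R\}$ to $C(I;\mathcal H^s)$.

For $u_0\in\mathcal H^3$ we have $u\in C^1(I;\mathcal H^1)$. Differentiating shows that the mass $\|u\|_{L^2}^2$ and the energy $\frac12\|\nabla u\|_{L^2}^2+\frac\mu4\|u\|_{L^4}^4$ are conserved. Density and continuous dependence extend this to data in $\mathcal H^1$.

### 5.5. Global bounds

Let $\mu=1$. The conservation laws bound $\|u(t)\|_{\mathcal H^1}$ in terms of $R$. The local construction can therefore be iterated with a fixed time step, which proves (a) and (b).

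By the chain rule, (25) holds for all $t$, and (24) gives
$$\|d\Phi_t(u_0)\|_{\mathcal H^\sigma\to\mathcal H^\sigma}\le Ce^{C|t|}\qquad(|\sigma|\le1).$$
Integrating along the segment from $u_0'$ to $u_0$ proves the first bound in (c). Taking $u_0'=0$ gives the second bound for $s=1$. Then (25) gives it for $s\le2$, and (25) with (26) gives it for $s\le3$.

For $\mu=-1$ the local arguments are unchanged. The conservation laws and $\|u\|_{L^4}^4\le\|u\|_{L^2}\|u\|_{L^6}^3$ give
$$\|u(t)\|_{\mathcal H^1}^2\le\|u_0\|_{\mathcal H^1}^2+C\|u_0\|_{L^2}\|u(t)\|_{\mathcal H^1}^3.$$
If $\|u_0\|_{L^2}\|u_0\|_{\mathcal H^1}$ is small, a continuity argument yields $\|u(t)\|_{\mathcal H^1}\le2\|u_0\|_{\mathcal H^1}$, so the solution is global. ∎
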